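\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Card}{\operatorname{Card}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\nn}[1]{[\![#1]\!]}

\begin{document}

\title[The optimal regularity for approximation by horseshoes]{The optimal regularity for the approximation of Lyapunov exponents by horseshoes without dominated splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a diffeomorphism whose derivative has modulus of continuity $r^{\alpha(\log(1/r))}$, where $\alpha$ is nonincreasing, and put $T_0=1$, $T_{k+1}=e^{T_k}$. If $\sum_k\alpha(T_k)=\infty$, then every hyperbolic ergodic measure with positive entropy is approximated by horseshoes, together with its entropy and all its Lyapunov exponents. Nothing is assumed about the Oseledec splitting. If the series converges, we construct a minimal area-preserving diffeomorphism of the two-torus with this regularity and with positive topological entropy. In particular, Katok's horseshoe theorem is false for $C^1$ surface diffeomorphisms.
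\end{abstract}

\maketitle

\section{Introduction}
Let $f$ be a $C^1$ diffeomorphism of a compact Riemannian manifold $M$ without boundary. A compact invariant set $\Lambda$ is \emph{hyperbolic} if $T_\Lambda M$ is the direct sum of two continuous invariant subbundles, one uniformly contracted and the other uniformly expanded by an iterate of $f$. It is \emph{locally maximal} if it is the largest invariant subset of one of its neighborhoods. We write $\mathcal M_f(\Lambda)$ for the set of invariant Borel probability measures on $\Lambda$. An ergodic measure $\mu$ has Lyapunov exponents $\lambda_1<\cdots<\lambda_l$, with multiplicities $n_1,\dots,n_l$ and Oseledec splitting $E_1\oplus\cdots\oplus E_l$. It is \emph{hyperbolic} if no $\lambda_i$ vanishes.

We measure the regularity of $df$ by a H\"older exponent which may decay at small scales. Throughout the paper, $\alpha:[1,\infty)\to(0,1]$ is a nonincreasing function such that $s\alpha(s)$ is nondecreasing and unbounded, and
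$$\omega(r)=r^{\alpha(\log(1/r))}\quad(0<r\le 1/e),\qquad \omega(r)=\omega(1/e)\quad(r\ge 1/e).$$
We say that $f$ is $C^{1,\omega}$ if $\|d_xf-d_yf\|\le C\omega(d(x,y))$ in the charts of a finite smooth atlas. Constant functions $\alpha$ give the H\"older classes. Define
$$T_0=1,\qquad T_{k+1}=e^{T_k},$$
and consider the following condition.

\begin{assumption}\label{ass}
$\sum_{k\ge0}\alpha(T_k)=\infty$.
\end{assumption}

Our first theorem says that this condition suffices for approximation by horseshoes, with no hypothesis on the Oseledec splitting.

\begin{theorem}\label{thmA}
Suppose that Assumption \ref{ass} holds. Let $f$ be a $C^{1,\omega}$ diffeomorphism of $M$ and let $\mu$ be a hyperbolic ergodic measure with $h_\mu(f)>0$. For every $\varepsilon>0$ there are an integer $m\ge1$ and a compact set $\Lambda^*$ such that, with $\Lambda=\bigcup_{i=0}^{m-1}f^i(\Lambda^*)$:
\begin{itemize}
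\item[(i)] $\Lambda^*$ is a locally maximal hyperbolic set of $f^m$, and $f^m|_{\Lambda^*}$ is conjugate to a full shift, hence topologically mixing.
\item[(ii)] $|h_{top}(f|_\Lambda)-h_\mu(f)|<\varepsilon$.
\item[(iii)] Every point of $\Lambda$ is within $\varepsilon$ of $\supp\mu$.
\item[(iv)] $d(\nu,\mu)<\varepsilon$ for all $\nu\in\mathcal M_f(\Lambda)$, where $d$ is a fixed metric for the weak* topology.
\item[(v)] $\Lambda$ carries a dominated splitting $\widetilde E_1\oplus_<\cdots\oplus_<\widetilde E_l$ with $\dim\widetilde E_i=n_i$, and
$$e^{(\lambda_i-\varepsilon)km}\|w\|\le\|d_xf^{km}(w)\|\le e^{(\lambda_i+\varepsilon)km}\|w\|$$
for all $x\in\Lambda$, $w\in\widetilde E_i(x)$ and $k\ge1$.
\end{itemize}
\end{theorem}

Our second theorem says that the condition is necessary, even for the existence of a single periodic point.

\begin{theorem}\label{thmB}
Suppose that Assumption \ref{ass} fails. Then there is a minimal area-preserving $C^{1,\omega}$ diffeomorphism of $\T^2$ with positive topological entropy.
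\end{theorem}

\begin{corollary}\label{cor}
Fix $d_0\ge2$. The following are equivalent.
\begin{itemize}
\item[(1)] $\sum_k\alpha(T_k)=\infty$.
\item[(2)] The conclusion of Theorem \ref{thmA} holds for all $C^{1,\omega}$ diffeomorphisms in dimension $d_0$ and all their hyperbolic ergodic measures with positive entropy.
\item[(3)] Every $C^{1,\omega}$ surface diffeomorphism with positive topological entropy has a periodic point.
\item[(4)] Every minimal $C^{1,\omega}$ diffeomorphism of $\T^2$ has zero topological entropy.
\end{itemize}
\end{corollary}

For example, Theorem \ref{thmA} applies if $\alpha(T_k)=1/k$ for large $k$, and this modulus is weaker than every H\"older modulus. Theorem \ref{thmB} applies if $\alpha(T_k)=k^{-p}$ with $p>1$. It also applies to $\omega(r)=r^{1/\log\log\cdots\log(1/r)}$, with any fixed number (at least two) of logarithms.

Approximation by horseshoes goes back to Katok \cite{Ka80}; see also the supplement by Katok and Mendoza in \cite{KH95}. Avila, Crovisier and Wilkinson \cite{ACW} added the splitting and the estimates in (v). These results require a H\"older derivative. In the $C^1$ category, Gelfert \cite{Ge16} constructed horseshoes when the splitting into stable and unstable spaces is dominated. Wang, Zou and Cao \cite{WZC}, whose paper is our starting point, obtained (i)--(v) when the whole Oseledec splitting is dominated. Cao, Mi and Zou \cite{CMZ} replaced domination by the existence of a continuous invariant extension of the splitting to a neighborhood of the support. Theorem \ref{thmA} has no hypothesis of this kind, but it restricts the modulus of $df$, so it does not contain these $C^1$ results. The statement that would contain all of them is the theorem of \cite{WZC} with its domination hypothesis deleted. Corollary \ref{cor} disproves that statement in every dimension $d_0\ge2$ and gives the exact regularity, on the scale above, at which it becomes true.

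Several failures of Pesin theory below H\"older regularity were known. Pugh \cite{Pu84} and Bonatti, Crovisier and Shinohara \cite{BCS} showed that stable manifolds may not exist; the measures in \cite{BCS} are carried by odometers and have zero entropy. Bochi \cite{Bo25} showed that periodic approximation of exponents fails for continuous linear cocycles. Herman asked whether positive entropy is compatible with minimality (see \cite[p.~141]{Ka80}), and Rees \cite{Re81} constructed a minimal homeomorphism of $\T^2$ with positive entropy. B\'eguin, Crovisier and Le Roux \cite[Section 1.2]{BCL} asked for the best regularity of such a map, and in particular whether it can be $C^1$. Corollary \ref{cor} answers this question. We do not treat their parallel question for strictly ergodic maps.

The proof of Theorem \ref{thmA} follows Katok's scheme. Its new step is the choice of a range of scales on which the Lyapunov charts degenerate slowly enough. Closing lemmas that use a finite range of times appear in \cite{AFLXZ}, and tower sequences of scales appear in the effective $C^2$ version of Katok's theorem by Fayad and Zhang \cite{FZ}. The proof of Theorem \ref{thmB} uses successive conjugations of a translation, as in Anosov--Katok \cite{AK70} and Rees. It also uses Newhouse's idea \cite{Ne78}, developed in \cite{DN05,BCF}, that without domination a $C^1$-small perturbation can turn growth of the derivative into entropy. The new step is to run such a horseshoe for a long time and then undo it, in such a way that the return trip displays different symbols from the outward trip.

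Section 2 collects the preliminary facts. Theorem \ref{thmA} is proved in Section 3. Theorem \ref{thmB} and Corollary \ref{cor} are proved in Section 4.

\section{Preliminaries}
Put $d_m(x,y)=\max_{0\le i<m}d(f^ix,f^iy)$, and let $B_m(x,\rho)$ be the open ball of radius $\rho$ for this metric. A set is \emph{$(m,\rho)$-separated} if its distinct points satisfy $d_m(x,y)>\rho$. The Brin--Katok theorem \cite{BK83} states that, for an ergodic measure $\mu$,
$$\lim_{\rho\to0}\liminf_{m\to\infty}-\frac1m\log\mu(B_m(x,\rho))=h_\mu(f)\quad\text{for $\mu$-almost every }x.$$

\subsection{Moduli of continuity}
The hypotheses on $\alpha$ imply that $\omega(r)$ is nondecreasing and that $\omega(r)/r$ is nonincreasing. For every $s\ge1$ we have
\begin{align}
\omega(r)&\le r^{\alpha(s)}&&\text{for }e^{-s}\le r\le 1/e,\label{om1}\\
\min\{1,e^sr\}&\le e^{s\alpha(s)}\omega(r)&&\text{for }r>0.\label{om2}
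\end{align}
The first inequality is the monotonicity of $\alpha$. The second follows by comparing $\omega(r)$ with $\omega(e^{-s})=e^{-s\alpha(s)}$.

\subsection{Dominated splitting}
An invariant splitting $\widetilde E_1\oplus\cdots\oplus\widetilde E_l$ with constant dimensions is \emph{dominated} if there is $m$ such that $\|d_xf^m(v)\|\le\frac12\|d_xf^m(w)\|$ for all unit vectors $v\in\widetilde E_i(x)$, $w\in\widetilde E_j(x)$ with $i<j$. We then write $\oplus_<$ for $\oplus$. A dominated splitting is continuous \cite[Appendix B]{BDV}.

\subsection{Lyapunov frames}
Let $\mu$ be a hyperbolic ergodic measure and let $d_0=\dim M$. Write $\R^{d_0}=\R^{n_1}\oplus\cdots\oplus\R^{n_l}$, and fix $\varepsilon>0$ with
\begin{equation}\label{gap}
10\varepsilon<\min_i|\lambda_i|,\qquad 10\varepsilon<\min_i(\lambda_{i+1}-\lambda_i).
\end{equation}
Call a matrix $A$ \emph{adapted} if it preserves each $\R^{n_i}$ and $e^{\lambda_i-\varepsilon}|v|\le|Av|\le e^{\lambda_i+\varepsilon}|v|$ for $v\in\R^{n_i}$. The next lemma is the Oseledec--Pesin reduction (see \cite{BP07}), which needs only $C^1$ regularity.

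\begin{lemma}\label{frames}
On an invariant set of full measure there is a measurable family of linear isomorphisms $C_x:\R^{d_0}\to T_xM$ such that $\|C_x\|\le1$ and $A_x=C_{fx}^{-1}\,d_xf\,C_x$ is adapted. The function $u(x)=\log\|C_x^{-1}\|$ satisfies $|u(fx)-u(x)|\le c_0$ for a constant $c_0>0$.
\end{lemma}
\begin{proof}
Declare the spaces $E_i(x)$ orthogonal, and for $v\in E_i(x)$ put
$$|v|_x^2=l\sum_{t\in\Z}e^{-2\lambda_it-2\varepsilon|t|}\|d_xf^t(v)\|^2 .$$
The series converges by the Oseledec theorem, and $\|v\|\le|v|_x$ on $T_xM$. Choose measurably an isometry $C_x$ onto $(T_xM,|\cdot|_x)$ sending $\R^{n_i}$ to $E_i(x)$. A shift of the summation index shows that $A_x$ is adapted. The last assertion follows from $C_{fx}^{-1}=A_xC_x^{-1}(d_xf)^{-1}$.
\end{proof}

\subsection{Shadowing for a sequence of maps}
We use the following standard form of the shadowing lemma.

\begin{lemma}\label{shadow}
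There is $\delta>0$, depending only on $\varepsilon$, the $\lambda_i$ and the $n_i$, with the following property. For $t\in\Z$ let $A_t$ be adapted, let $\rho_t>0$ satisfy $|\log(\rho_{t+1}/\rho_t)|\le\varepsilon$, and let $g_t:\{|v|\le\rho_t\}\to\R^{d_0}$ be a $C^1$ map with $\|dg_t-A_t\|\le\delta$ and $|g_t(0)|\le\delta\rho_t$. Then there is a unique sequence with $|v_t|\le\rho_t$ and $g_t(v_t)=v_{t+1}$. Moreover, there are splittings $\R^{d_0}=\bigoplus_iF_i(t)$ with $\dim F_i(t)=n_i$, $d_{v_t}g_t(F_i(t))=F_i(t+1)$ and
$$e^{\lambda_i-2\varepsilon}|w|\le|d_{v_t}g_t(w)|\le e^{\lambda_i+2\varepsilon}|w|\qquad(w\in F_i(t)).$$
\end{lemma}
\begin{proof}
Use the norm $\sup_t|v_t|/\rho_t$ on sequences, and put $(\mathcal Av)_{t+1}=A_tv_t$ and $\mathcal N(v)_{t+1}=g_t(v_t)-A_tv_t$. By \eqref{gap}, $\mathcal A$ has norm at most $e^{-8\varepsilon}$ on the blocks with $\lambda_i<0$, and so does $\mathcal A^{-1}$ on the other blocks. Hence $I-\mathcal A$ has an inverse bounded in terms of $\varepsilon$. For small $\delta$ the map $(I-\mathcal A)^{-1}\mathcal N$ is a contraction of the closed unit ball. This gives the first assertion.

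For $j<l$, by \eqref{gap}, the forward graph transform of the matrices $d_{v_t}g_t$ contracts the families of linear graphs of slope at most one over $\bigoplus_{i>j}\R^{n_i}$. The backward graph transform does the same over $\bigoplus_{i\le j}\R^{n_i}$. The fixed families have slope $O(\delta)$. Their intersections give invariant spaces $F_i(t)$ that are $O(\delta)$-close to $\R^{n_i}$, and the estimate follows for small $\delta$.
\end{proof}

\section{The proof of Theorem \ref{thmA}}
To close orbit segments at a scale $r$, we need only segments whose length is polynomial in $1/r$. Thus only finitely many steps of the sequence $T_k$ are involved, and on that range $df$ is H\"older with a small exponent $\beta$. We first use Assumption \ref{ass} to find a range on which $u$ grows along most orbits with slope at most $\varepsilon\beta$. We then select the segments, shadow their concatenations, and verify (i)--(v).

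Write $h=h_\mu(f)$. We may assume \eqref{gap} and $10\varepsilon<h$, and it is enough to prove (ii) and (v) with $3\varepsilon$ in place of $\varepsilon$. Choose finitely many continuous functions $\varphi_j$ and $\varepsilon'>0$ such that $d(\nu,\mu)<\varepsilon$ whenever $|\int\varphi_j\,d\nu-\int\varphi_j\,d\mu|\le2\varepsilon'$ for all $j$. By the theorems of Birkhoff, Brin--Katok, Egorov and Lusin, there are $\rho>0$, $m_0$ and a compact set $K\subseteq\supp\mu$ with $\mu(K)>3/4$, on which $C_x$ is defined and continuous, such that
\begin{equation}\label{K}
\mu(B_m(x,2\rho))\le e^{-m(h-\varepsilon)},\qquad
\Big|\frac1m\sum_{i=0}^{m-1}\varphi_j(f^ix)-\int\varphi_j\,d\mu\Big|\le\varepsilon'
\end{equation}
for all $x\in K$, $m\ge m_0$ and all $j$. In particular $u$ is bounded on $K$.

\begin{lemma}\label{temper}
There are arbitrarily large $k$ for which $n=T_k$ and $\beta=\alpha(T_{k+3})$ satisfy $\beta\ge1/n$, and
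$$K'=\{x\in K:\ u(f^tx)\le n+\varepsilon\beta|t|\text{ for all }|t|\le T_{k+2}\}$$
has measure at least $1/2$.
\end{lemma}
\begin{proof}
Let $Z_k=\{T_k<u\le T_{k+3}\}$. Each point lies in at most three of these sets, so $\sum_k(\mu(Z_k)+1/T_k)<\infty$. By Assumption \ref{ass}, infinitely many $k$ satisfy
$$\mu(Z_k)+\frac1{T_k}\le\min\Big\{1,\frac{\varepsilon}{8c_0}\Big\}\,\alpha(T_{k+3}).$$
Take such a $k$ with $u\le n$ on $K$ and $n+c_0T_{k+2}\le T_{k+3}$. Then $\beta\ge1/n$. Apply the maximal ergodic inequality to $f$ and to $f^{-1}$. Outside a set of measure at most $2c_0\mu(Z_k)/(\varepsilon\beta)\le1/4$, we obtain
$$\Card\{1\le i\le t:\ f^{\pm i}x\in Z_k\}\le\varepsilon\beta t/c_0$$
for both signs and all $t\ge1$. Let $x\in K$ be such a point and let $0\le t\le T_{k+2}$. Let $t'\in[0,t]$ be the last time with $u(f^{t'}x)\le n$. Up to time $t$ we have $u\le n+c_0t\le T_{k+3}$, so $f^ix\in Z_k$ for $t'<i\le t$. Therefore $u(f^tx)\le n+c_0(t-t')\le n+\varepsilon\beta t$. The same argument applies to negative times.
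\end{proof}

Fix $k$ as in Lemma \ref{temper}, large enough for the estimates below, and put
$$r=e^{-n^3},\qquad J=\lceil r^{-3d_0}\rceil .$$
The manifold can be divided into at most $J$ measurable sets of diameter at most $r^2$. So there is $P\subseteq K'$ with $\diam P\le r^2$ and $\mu(P)\ge1/(2J)$. The measures of the sets $f^{-jJ}P$, $0\le j<4J$, add up to at least $2$. Hence the measures of their pairwise intersections add up to at least $1$, and there is $m$ with
$$J\le m\le4J^2\le T_{k+2},\qquad \mu(P\cap f^{-m}P)\ge\frac1{8J^2}\ge\frac1{8m^2}.$$
By \eqref{K}, a maximal $(m,\rho)$-separated subset of $P\cap f^{-m}P$ has at least $e^{m(h-\varepsilon)}/(8m^2)$ points. Choose a subset $Y$ of it with $\Card Y=\lceil e^{m(h-2\varepsilon)}\rceil$.

Put $\Psi_x=\exp_x\circ\, C_x$. For $\mathbf y=(y_j)\in Y^\Z$ and $t=jm+i$ with $0\le i<m$, set $i^*=\min\{i,m-i\}$ and
$$x_t=f^iy_j,\qquad\rho_t=re^{-\varepsilon i^*},\qquad g_t=\Psi_{x_{t+1}}^{-1}\circ f\circ\Psi_{x_t}.$$
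Both $y_j$ and $f^my_j$ belong to $K'$, so
\begin{equation}\label{ubound}
u(x_t)\le n+\varepsilon\beta i^* .
\end{equation}

\begin{lemma}
If $k$ is large, the maps $g_t$ satisfy the hypotheses of Lemma \ref{shadow} with $A_t=A_{x_t}$.
\end{lemma}
\begin{proof}
We have $\log(1/\rho_t)\le n^3+\varepsilon m\le T_{k+3}$, so \eqref{om1} gives $\omega(\rho_t)\le\rho_t^\beta$. The map $\Psi_{fx_t}^{-1}\circ f\circ\Psi_{x_t}$ fixes $0$. On the ball of radius $\rho_t$, its derivative differs from $A_t$ by at most
$$Ce^{u(fx_t)}\omega(\rho_t)\le Ce^{c_0+n+\varepsilon\beta i^*}\,r^\beta e^{-\varepsilon\beta i^*}\le Ce^{c_0+n-n^2},$$
where $C$ does not depend on $k$. This map equals $g_t$ unless $i=m-1$. In that case we compose it with $\Psi_{y_{j+1}}^{-1}\circ\Psi_{f^my_j}$. The two base points lie in $K$, at distance at most $r^2$. Since $C_x$ is continuous on the compact set $K$, this change of charts moves $0$ by $O(r^2)=o(\rho_t)$, and its derivative on a ball of radius $O(r)$ tends uniformly to $I$ as $k\to\infty$.
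\end{proof}

Let $(v_t)$ be given by Lemma \ref{shadow}, and put $\Theta(\mathbf y)=\Psi_{y_0}(v_0)$. Then
\begin{equation}\label{close}
f^t\Theta(\mathbf y)=\Psi_{x_t}(v_t),\qquad d(f^t\Theta(\mathbf y),x_t)\le r .
\end{equation}
By uniqueness, $\Theta$ has closed graph, hence is continuous, and it intertwines the shift with $f^m$. It is injective because $Y$ is $(m,\rho)$-separated and $2r<\rho$. Put $\Lambda^*=\Theta(Y^\Z)$. We verify (v) first.

(v) For $z=f^t\Theta(\mathbf y)$ let $\widetilde E_i(z)=d_{v_t}\Psi_{x_t}(F_i(t))$. By \eqref{ubound}, $\|d_{v_t}\Psi_{x_t}\|\le2$ and $\|(d_{v_t}\Psi_{x_t})^{-1}\|\le2e^{n+\varepsilon m/2}$. Since $4e^{n+\varepsilon m/2}\le e^{\varepsilon m}$, Lemma \ref{shadow} gives
$$\big|\log\|d_zf^{\kappa m}(w)\|-\lambda_i\kappa m\big|\le3\varepsilon|\kappa|m$$
for all $\kappa\in\Z$ and all unit vectors $w\in\widetilde E_i(z)$. By \eqref{gap}, these bounds characterize $\widetilde E_i(z)$. So this space does not depend on the choice of $t$ and $\mathbf y$, and the splitting is $df$-invariant. It is dominated because $e^{-4\varepsilon m}\le1/2$.

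(i) By (v), $\Lambda^*$ is hyperbolic for $f^m$, and $\Theta$ is the required conjugacy. An $f^m$-orbit that stays close to $\Lambda^*$ follows a pseudo-orbit in $\Lambda^*$. The full shift has the shadowing property, so this orbit stays close to a true orbit in $\Lambda^*$. By hyperbolicity the two orbits coincide. Thus $\Lambda^*$ is locally maximal.

(ii) We have $h_{top}(f|_\Lambda)=\frac1m\log\Card Y\in[h-2\varepsilon,h]$.

(iii) This follows from \eqref{close}, since $x_t\in\supp\mu$.

(iv) For small $r$, \eqref{K} and \eqref{close} show that every limit of Birkhoff averages of $\varphi_j$ along an orbit in $\Lambda$ is within $2\varepsilon'$ of $\int\varphi_j\,d\mu$. By the Birkhoff theorem the same holds for $\int\varphi_j\,d\nu$, for every $\nu\in\mathcal M_f(\Lambda)$. This completes the proof. \qed

\section{The proof of Theorem \ref{thmB}}
The diffeomorphism will be the limit of maps $f_n=H_nRH_n^{-1}$, where $R$ is a minimal translation. The map $f_n$ will have exponentially many orbits of a certain length $q_n$ that are separated at a scale independent of $n$. Along these orbits the derivative grows exponentially and then decays again. This growth lets us perform one iterate of a horseshoe, or of its inverse, by very small perturbations during each passage of length $q_n$. The map $f_{n+1}$ runs this horseshoe forward during about half of the passages and backward during the other half, so it is again conjugate to $R$. Each state of the horseshoe is visited twice. A rescaling between the two runs makes the two visits display disjoint sets of digits, and so almost no separated orbits are lost.

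\subsection{The translation and its towers}
Assume $\sum_k\alpha(T_k)<\infty$. Let $a_{-1}=1$ and let $a_0$ be a large power of $3$. For $n\ge0$ put
$$q_n=a_na_{n-1},\qquad\varepsilon_n=100\,\alpha(q_n)+q_n^{-1/2},$$
and choose $a_{n+1}\in[e^{\varepsilon_nq_n},3e^{\varepsilon_nq_n})$ to be a power of $2$ if $n+1$ is odd and a power of $3$ if $n+1$ is even. From $q_{n+1}\ge e^{\sqrt{q_n}}$ we get $q_n\ge9T_{n+2}^2$ by induction. Dominated convergence then gives
\begin{equation}\label{sum}
\sum_{n\ge0}\Big(\varepsilon_n+\frac1{a_n}\Big)\longrightarrow0\qquad\text{as }a_0\to\infty .
\end{equation}
This is the only use of the convergence of the series. Below, $C$ denotes absolute constants, and every numerical inequality holds for all $n$ at once when $a_0$ is large enough. In particular,
\begin{equation}\label{growth}
e^{\sqrt{q_n}}\le a_{n+1}\le e^{2\varepsilon_nq_n}\le e^{q_n}.
\end{equation}

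Let $\mathbf e_n=(1,0)$ for odd $n$ and $\mathbf e_n=(0,1)$ for even $n$, and write $(x,y)_n=x\mathbf e_n+y\mathbf e_{n+1}$. Put
$$\theta_n=\sum_{j=0}^n\frac{\mathbf e_j}{a_j},\qquad\theta=\lim_{n\to\infty}\theta_n,\qquad R(z)=z+\theta\quad(z\in\T^2=\R^2/\Z^2).$$
For $n\ge1$, the coordinates of $\theta_n$ have the coprime denominators $a_n$ and $a_{n-1}$. So the points $t\theta_n$, $0\le t<q_n$, are exactly the points $(i/a_n,j/a_{n-1})_n$ of $\T^2$. Also
\begin{equation}\label{drift}
|t\theta-t\theta_n|\le 2q_n/a_{n+1}\qquad(0\le t\le q_n).
\end{equation}
It follows that $R$ is minimal. For $j=1,2,3$ let
$$I_n^j=\Big\{y:\ |y|\le\frac1{2a_{n-1}}-\frac j{a_{n-1}^2}\Big\},\qquad Q_n=\Big\{(x,y)_n:\ |x|\le\frac1{4a_n},\ y\in I_n^1\Big\}.$$
By \eqref{drift}, the rectangles $Q_n+t\theta$, $0\le t<q_n$, are pairwise disjoint. We call them the \emph{levels of the $n$-th tower}.

All the auxiliary diffeomorphisms below are smooth and preserve area. For such a map put $\nn\varphi=\max\{\|d^j\varphi^{\pm1}\|_\infty^{1/j}:j=1,2,3\}$. The chain rule gives $\nn{\varphi\psi}\le2\nn\varphi\nn\psi$. The flow of a Hamiltonian $\mathcal H(x,y)$ is that of the vector field $(-\partial_y\mathcal H,\partial_x\mathcal H)$.

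\begin{lemma}\label{gather}
Let $n\ge1$ and $s,s'\in[a_n^{-10},a_n^{-2}]$. There is a diffeomorphism $G$ supported in the interior of $Q_n$ such that $\nn G\le\exp(q_{n-1}^6)$ and
$$G((x,y)_n)=(x/s',-s'y)_{n-1}\qquad\text{for }|x|\le2ss',\ y\in I_n^2 .$$
\end{lemma}
\begin{proof}
Multiply the Hamiltonian $-xy$ by a cutoff that is supported inside $Q_n$ and equals $1$ for $|x|\le1/(8a_n)$, $y\in I_n^2$. In the coordinates $(a_nx,a_{n-1}y)$ the vector field can be taken with $C^3$ norm at most $Ca_{n-1}^4$. Flow for the time $\log(1/s')\le10q_{n-1}$. This sends the given points to $(x/s',s'y)_n$, and by Gronwall's inequality the resulting map has $\nn{\cdot}\le a_n^C\exp(Cq_{n-1}^5)$. Compose it with a twist that is supported in the disc of radius $1/(8a_n)$ about $0$ and equals the quarter turn $(x,y)_n\mapsto(x,-y)_{n-1}$ on the disc of half that radius.
\end{proof}

\subsection{A horseshoe made of shears}
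Let $B=100$ and
$$\mathcal D_j=\Big\{\sum_{i=0}^{j-1}\sigma_iB^{-i}:\ \sigma_i\in\{0,1\}\Big\}.$$
We call $\sigma_i$ the \emph{digit in position $i$}. Distinct elements of $\mathcal D_j$ differ by at least $B^{1-j}$. Fix a smooth function $\chi$ that equals $1$ on $[-10,10]$ and is supported in $[-11,11]$.

The model depends on a number $K\ge1$ and an integer $\ell\ge1$. Put $N=B^{2\ell}$. On the $(X,Y)$-plane, let $S^c$ be the time-$c$ map of $-\chi(X/K)\chi(Y)Y^2/2$, and let $V$ be the time-one map of
$$\sum_{\xi\in\mathcal D_{2\ell}}\chi(N(X-\xi))\,\chi(Y/K)\Big[\frac{N-1}2(X-\xi)^2-\xi(X-\xi)\Big].$$
The map $V$ is supported in the pairwise disjoint strips
$$\Sigma(\xi)=\{|X-\xi|\le11/N,\ |Y|\le11K\}.$$
Define $F=S^1VS^{-1/N}$.

\begin{lemma}\label{model}
\begin{itemize}
\item[(1)] For $|c|\le1$, the map $S^c$ is $C/K$-close to the identity in $C^3$ in the coordinates $(X/K,Y)$. The same holds for $V^{\pm1}$ on $\Sigma(\xi)$ in the coordinates $(N(X-\xi),Y/K)$.
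\item[(2)] Write $\xi\in\mathcal D_{2k\ell}$ as $\sum_{j=1}^kN^{1-j}\xi_j$ with $\xi_j\in\mathcal D_{2\ell}$, and consider the rectangle $|X-\xi|\le2N^{-k}$, $|Y|\le5$. For $1\le j\le k$, both $S^{-1/N}F^{j-1}$ and $VS^{-1/N}F^{j-1}$ send it into $\Sigma(\xi_j)$. On this rectangle $F^k$ is affine, with linear part
$$\begin{pmatrix}1&0\\c&1\end{pmatrix}\diag(N^k,N^{-k}),\qquad0\le c\le1 .$$
\end{itemize}
\end{lemma}
\begin{proof}
In the coordinates of (1), each vector field is $1/K$ times a field with uniformly bounded $C^3$ norm. This proves (1).

Let $\zeta\in\mathcal D_{2\ell}$, $|X-\zeta|\le2/N$ and $|Y|\le5$. The three factors of $F$ send $(X,Y)$ successively to
$$(X-Y/N,\,Y),\qquad(X-Y/N,\,Y'),\qquad(N(X-\zeta),\,Y'),$$
where $Y'=Y/N+N(X-\zeta)-X$. Indeed, $|X-Y/N-\zeta|\le7/N$ and $|Y'|\le5$, so the cutoffs equal $1$ along these trajectories. Apply this with $\zeta=\xi_1,\dots,\xi_k$ in turn. The linear part of $F^k$ is the $k$-th power of $\left(\begin{smallmatrix}N&0\\N-1&1/N\end{smallmatrix}\right)$, and by induction its lower left entry lies in $[0,N^k]$.
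\end{proof}

\subsection{The conjugacies}
We construct diffeomorphisms $h_n$, $n\ge1$, that are supported in the $n$-th tower and preserve each of its levels. Put
$$H_n=h_1\circ\cdots\circ h_n,\qquad f_n=H_nRH_n^{-1}.$$
Together with $h_n$ we choose a number $r_n>0$, positive integers $\ell_n,L_n,\tau_n$ with $2\ell_n\mid L_n$ and $\tau_n<q_n$, and a set $\mathcal S_n\subseteq\{0,\dots,\ell_n-1\}$. A position $i\in[0,L_n)$ is \emph{$n$-visible} if its remainder modulo $2\ell_n$ lies in $\mathcal S_n$. Let $v_n$ be the number of such positions, so that $v_n\le L_n/2$. For $\xi\in\mathcal D_{L_n}$ put
\begin{align*}
U_n&=\{(x,y)_n:\ |x|\le2r_n,\ y\in I_n^2\},\\
U_n(\xi)&=\{(x,y)_n:\ |x/r_n-\xi|\le2B^{-L_n},\ y\in I_n^2\}\subseteq U_n .
\end{align*}

\begin{lemma}\label{induction}
These objects can be chosen so that, for some $\rho>0$ and all $n\ge1$:
\begin{itemize}
\item[(P1)] $\nn{H_n}\le\exp(q_n^2)$, \ $\exp(-q_{n-1}^2)\le r_n\le a_n^{-4}$, \ $\ell_n\le q_{n-1}$, \ $L_n\le q_n$, \ and $v_n\ge q_n/4$.
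\item[(P2)] $H_n$ is affine on $U_n$, with linear part of norm at most $\exp(q_{n-1}^2)$.
\item[(P3)] $H_n$ is affine on each $U_n(\xi)+\tau_n\theta$. In the coordinates $(x,y)_n$ its linear part is $A\diag(B^{L_n},B^{-L_n})$, where $\|A\|\le\exp(q_{n-1}^2)$.
\item[(P4)] If $\xi,\zeta\in\mathcal D_{L_n}$ differ in an $n$-visible position, then for some $0\le t<q_n$ the sets $H_nR^tU_n(\xi)$ and $H_nR^tU_n(\zeta)$ are at distance at least $\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
For $n=1$ take $\ell_1=\tau_1=1$, $\mathcal S_1=\{0\}$, $L_1=q_1$ and $r_1=a_1^{-4}$. Then $v_1=q_1/2$. Let $G$ be given by Lemma \ref{gather} with $s=s'=a_1^{-2}$. Let $F$ be the model with $K=\ell=1$, and let $\Psi(X,Y)=(sX,sY)_0$. For $z\in Q_1$ put
$$h_1(z+\theta)=\Psi F^{q_1/2}\Psi^{-1}G(z)+\theta ,$$
and put $h_1(z+t\theta)=G(z)+t\theta$ on the other levels. On $U_1$ we have $G((x,y)_1)=\Psi(x/r_1,-y)$, so (P2) and (P3) follow from Lemma \ref{model}(2). Also $\nn{h_1}\le a_1^CC^{q_1}\exp(q_0^6)$, which gives (P1). The finitely many compact sets $H_1U_1(\xi)$ are disjoint. We let $\rho$ be the least distance between two of them, and then (P4) holds with $t=0$.

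Suppose that step $n$ is complete. Abbreviate
$$a=a_{n+1},\quad q=q_n,\quad\ell=\ell_n,\quad L=L_n,\quad r=r_n,\quad\tau=\tau_n,\quad E=\exp(q_{n-1}^2).$$
By (P1), \eqref{growth} and \eqref{drift},
\begin{equation}\label{sizes}
L\ge q/2,\qquad B^\ell\le E\le a^{1/100},\qquad|t\theta-t\theta_{n+1}|\le e^{-q^8}\quad(0\le t\le q_{n+1}).
\end{equation}

\emph{Step 1: two copies of the model.}
Let $p$ be the least multiple of $2\ell$ with $B^p\ge a$, and put $K=B^p$. Then $a\le K\le a^2$ and $p\le\varepsilon_nq$. Put
$$\ell_{n+1}=L-p,\qquad s=rK^{-4},\qquad s'=rK^{-3},\qquad r_{n+1}=ss'.$$
We use the model with parameters $K$ and $\ell_{n+1}$, so that $N=B^{2L}/K^2$. For $\iota\in\{0,1\}$ let
$$\Psi_\iota(X,Y)=(B^{-\iota\ell}sX,\ B^{\iota\ell}s'Y)_n,$$
and let $S_\iota^c,V_\iota,F_\iota$ be the conjugates of $S^c,V,F$ by $\Psi_\iota$. They are supported in the disc of radius $a^{-3/2}$ about $0$.

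Let $P^c$ be the time-$c$ map of $(\ell\log B)\chi(100ax)\chi(100ay)\,xy$ in the coordinates $(x,y)_n$. It is supported in the interior of $Q_{n+1}$, within distance $1/a$ of $0$. The map $P=P^1$ satisfies $P\Psi_0=\Psi_1$ on $[-11K,11K]^2$. Therefore
\begin{equation}\label{conj}
F_1=PF_0P^{-1}.
\end{equation}

\emph{Step 2: the passages.}
Consider the times $t\in[0,q_{n+1})$ for which $t\theta_{n+1}$ lies on the segment $\{(0,y)_n:y\in I_n^3\}$. They correspond to the points of $a^{-1}\Z\cap I_n^3$. Since $q_{n+1}/q=a/a_{n-1}$, their number lies between $(1-6/a_{n-1})q_{n+1}/q-1$ and $q_{n+1}/q$. At each of these times $t\theta\in Q_n$, so any two of them differ by at least $q$.

Discard the first and the last of these times, and put $b=\lceil\sqrt a\,\rceil$. Among the remaining times choose $t_1<\cdots<t_{2(k+1+b)}$ with $k$ as large as possible. Then
\begin{equation}\label{count}
(1-7/a_{n-1})\,q_{n+1}/q\le2k\le q_{n+1}/q .
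\end{equation}
The intervals $[t_j,t_j+q)$ are disjoint and contained in $(0,q_{n+1}-1)$. We call them \emph{passages}.

By \eqref{sizes}, the discs of radius $1/a$ about $0$ and about each $t_j\theta$ lie in $U_n$. For $\xi\in\mathcal D_{2\ell_{n+1}}$, let $\xi^{(\iota)}\in\mathcal D_L$ consist of the first $L$ digits of $B^{-4p-\iota\ell}\xi$. Then
\begin{equation}\label{incl}
\Psi_\iota\Sigma(\xi)+t_j\theta\subseteq U_n(\xi^{(\iota)})\qquad\text{for all }j .
\end{equation}
Indeed, a point $(x,y)_n$ of the left side lies in $U_n$ and satisfies
$$|x/r-\xi^{(\iota)}|\le\tfrac{100}{99}B^{-L}+11K^{-4}/N+Ee^{-q^8}\le2B^{-L}.$$

\emph{Step 3: the definition of $h_{n+1}$.}
For $0<t<q_{n+1}$ we define a diffeomorphism $\Delta_t$ supported in $Q_{n+1}$. It is the identity unless $t=t_j$ or $t=t_j+\tau$ for some $j$. The pairs $(\Delta_{t_j},\Delta_{t_j+\tau})$ are, in order:
\begin{itemize}
\item[(a)] $(S_0^{-1/N},V_0)$, then $k-1$ copies of $(S_0^{1-1/N},V_0)$, then $(S_0^1,\id)$;
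\item[(b)] $b$ copies of $(P^{1/b},\id)$;
\item[(c)] $(S_1^{-1},V_1^{-1})$, then $k-1$ copies of $(S_1^{1/N-1},V_1^{-1})$, then $(S_1^{1/N},\id)$;
\item[(d)] $b$ copies of $(P^{-1/b},\id)$.
\end{itemize}
Put $W_0=\id$ and $W_t=\Delta_tW_{t-1}$. The four groups compose to $F_0^k$, $P$, $F_1^{-k}$ and $P^{-1}$ respectively. Hence $W_{q_{n+1}-1}=\id$ by \eqref{conj}. Let $G$ be given by Lemma \ref{gather} for $n+1$, $s$ and $s'$, and define
$$h_{n+1}(z+t\theta)=W_tG(z)+t\theta\qquad(z\in Q_{n+1},\ 0\le t<q_{n+1}).$$
Finally, put
$$L_{n+1}=2k\ell_{n+1},\qquad\tau_{n+1}=t_{k+1},\qquad\mathcal S_{n+1}=\{0\le i<L-5p:\ i\bmod\ell\in\mathcal S_n\}.$$

\emph{Step 4: proof of \textup{(P1)}.}
By Lemma \ref{model}(1) and the definition of $P^c$, we have $\nn{\Delta_t}\le e^{Cq}$. Hence
$$\nn{H_{n+1}}\le4\exp(q^2+q^6)\,(2e^{Cq})^{q_{n+1}}\le\exp(q_{n+1}^2).$$
The bounds on $r_{n+1}$, $\ell_{n+1}$ and $L_{n+1}$ follow from $a^{-20}\le r_{n+1}\le a^{-4}$, $\ell_{n+1}\le L$ and \eqref{count}. Since $v_n=L\Card(\mathcal S_n)/(2\ell)$, we have
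$$v_{n+1}=k\Card(\mathcal S_{n+1})=2k\,v_n(1-5p/L).$$
Consequently
$$\frac{v_{n+1}}{q_{n+1}}\ge\Big(1-\frac7{a_{n-1}}\Big)(1-10\varepsilon_n)\frac{v_n}{q_n}.$$
This inequality holds at the earlier steps too. As $v_1/q_1=1/2$, \eqref{sum} gives $v_{n+1}\ge q_{n+1}/4$.

\emph{Step 5: proof of \textup{(P2)} and \textup{(P3)}.}
For $z=(x,y)_{n+1}\in U_{n+1}$ we have
\begin{equation}\label{Gform}
G(z)=\Psi_0(x/r_{n+1},-y)\in U_n .
\end{equation}
So $H_{n+1}=H_nG$ is affine on $U_{n+1}$, with linear part of norm at most $E/s'\le e^{q^2}$. For $z\in U_{n+1}(\xi)$,
$$H_{n+1}(z+\tau_{n+1}\theta)=H_n\big(\Psi_0F^k(x/r_{n+1},-y)+t_{k+1}\theta\big),$$
and the argument of $H_n$ lies in $U_n$. Since $N^k=B^{L_{n+1}}$, Lemma \ref{model}(2) applies. Diagonal matrices commute, so we obtain (P3) with $\|A\|\le2E/r_{n+1}\le e^{q^2}$.

\emph{Step 6: proof of \textup{(P4)}.}
Let $\xi\in\mathcal D_{L_{n+1}}$ have blocks $\xi_1,\dots,\xi_k$, as in Lemma \ref{model}(2), and let $1\le j\le k$. By \eqref{Gform} and that lemma, $W_tG(U_{n+1}(\xi))$ lies in $\Psi_0\Sigma(\xi_j)$ throughout the $j$-th passage of (a). It lies in $\Psi_1\Sigma(\xi_j)$ throughout the $(k+1-j)$-th passage of (c), which visits the same two states of the model in reverse order. Let $t_{j,0}$ and $t_{j,1}$ be the starting times of these two passages. They do not depend on $\xi$. By \eqref{incl},
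\begin{equation}\label{follow}
H_{n+1}R^{t_{j,\iota}+t}U_{n+1}(\xi)\subseteq H_nR^tU_n(\xi_j^{(\iota)})\qquad(0\le t<q,\ \iota=0,1).
\end{equation}

Suppose that $\xi$ and $\zeta$ differ in an $(n+1)$-visible position. Then for some $j$ the blocks $\xi_j$ and $\zeta_j$ differ in a position $i\in\mathcal S_{n+1}$. Choose $\iota\in\{0,1\}$ with $(i+\iota\ell)\bmod2\ell\in\mathcal S_n$. Since $2\ell\mid p$ and $i<L-5p$, the position $i+4p+\iota\ell$ is $n$-visible. The numbers $\xi_j^{(\iota)}$ and $\zeta_j^{(\iota)}$ differ in that position. Now \eqref{follow} and (P4) at step $n$ give (P4) at step $n+1$, with the same $\rho$.
\end{proof}

\subsection{Convergence}
\begin{lemma}\label{conv}
The maps $f_n$ converge in $C^1$ to an area-preserving $C^{1,\omega}$ diffeomorphism $f$.
\end{lemma}
\begin{proof}
We keep the notation of the inductive step. Write $h_{n+1}=wg$, where $g$ and $w$ act on the level $Q_{n+1}+t\theta$ by $G$ and $W_t$ respectively. Let $\Delta$ act on this level by $\Delta_t$ for $0<t<q_{n+1}$, and be the identity elsewhere. Since $W_0=W_{q_{n+1}-1}=\id$, we have $wRw^{-1}=\Delta R$. The copies of $G$ on consecutive levels cancel in $gRg^{-1}$, which leaves
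$$gRg^{-1}=\gamma R,\qquad\gamma=GR^{q_{n+1}}G^{-1}R^{-q_{n+1}}.$$
The supports of $\gamma$ and $w$ are disjoint. Therefore
$$f_{n+1}=\varphi_nf_n,\qquad\varphi_n=(H_n\gamma H_n^{-1})(H_n\Delta H_n^{-1}).$$
We claim that
\begin{equation}\label{small}
\|d\varphi_n-I\|\le a^{-1/3},\qquad\|d^2\varphi_n\|\le e^{5q}.
\end{equation}

By \eqref{sizes}, $R^{q_{n+1}}$ is the translation by a vector of length at most $e^{-q^8}$. Regard this vector as a variable. As a function of the vector and the point, $H_n\gamma H_n^{-1}$ has derivatives up to order three bounded by $e^{Cq^6}$, by (P1) and Lemma \ref{gather}. It is the identity when the vector is zero. So it is $a^{-1}$-close to the identity in $C^2$.

Next, the support of $\Delta$ is covered by $\Delta$-invariant pieces on each of which $H_n$ is affine. At the times $t_j$ this follows from (P2). At the times $t_j+\tau$ it follows from \eqref{incl} and (P3). On the image of each piece, $H_n\Delta H_n^{-1}$ is the conjugate, by an affine map $\mathcal L$, of a map that is $CE/\sqrt a$-close to the identity in $C^2$. We check that the linear part of $\mathcal L$ is $\sigma A'$, where $\sigma\ge rK^{-2}B^{-L}$, $|\det A'|=1$ and $\|A'\|\le E^2$.
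\begin{itemize}
\item For $P^{\pm1/b}$ use the coordinates $(ax,ay)$, in which the vector field has $C^3$ norm at most $C\ell$. Here $\sigma=1/a$.
\item For $S_\iota^c$ use the coordinates of Lemma \ref{model}(1). The two axes are scaled by $sK$ and $s'$, and both numbers equal $\sigma=rK^{-3}$.
\item For $V_\iota^{\pm1}$ use the coordinates of Lemma \ref{model}(1), and include the diagonal factor of (P3). The two axes are scaled by $B^Ls/N$ and $B^{-L}s'K$, and both numbers equal $\sigma=rK^{-2}B^{-L}$.
\end{itemize}
In each case $A'$ is the linear part in (P2) or the matrix $A$ in (P3), possibly multiplied by $\diag(B^{-\ell},B^\ell)$. Thus the derivative of $H_n\Delta H_n^{-1}$ differs from $I$ by at most $CE^5/\sqrt a$, and its second derivative is at most $CE^7/\sigma\le a^5B^q$. Since $\log B<4.7$, \eqref{small} follows from \eqref{growth} and \eqref{sizes}.

Write $df_{n+1}=(I+\Phi_n)\,df_n$, where $\Phi_n=d\varphi_n\circ f_n-I$. By \eqref{small}, $C_1=\sup_n\|df_n\|$ is finite. Using \eqref{om2} with $s=6q$, and $a\ge e^{100q\alpha(q)}$, we get
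\begin{align*}
\|\Phi_n(z)-\Phi_n(z')\|&\le2C_1a^{-1/3}\min\{1,e^{6q}d(z,z')\}\\
&\le2C_1a^{-1/3}e^{6q\alpha(q)}\,\omega(d(z,z'))\le2C_1a^{-1/4}\,\omega(d(z,z')).
\end{align*}
So the norms of the $\Phi_n$ are summable in the Banach algebra of matrix functions with modulus of continuity $O(\omega)$, and $df_n$ converges in this algebra. Each $\varphi_n$ has fixed points, so by \eqref{small} it is $a_{n+1}^{-1/3}$-close to the identity. Hence $f_n$ converges in $C^1$ to a $C^{1,\omega}$ map $f$. This map has Jacobian $1$ and degree $1$, so it is a diffeomorphism.
\end{proof}

\subsection{Entropy and minimality}
\begin{lemma}\label{entropy}
$h_{top}(f)\ge\frac14\log2$.
\end{lemma}
\begin{proof}
We use a subadditivity argument that also appears in \cite[Section 1]{FZ}. Let $\mathcal U$ be a finite cover of $\T^2$ by open sets of diameter less than $\rho$. Let $\mathcal N(g,m)$ be the least cardinality of a subcover of $\bigvee_{t=0}^{m-1}g^{-t}\mathcal U$. Since $f_n^tH_n=H_nR^t$, (P4) gives $\mathcal N(f_n,q_n)\ge2^{v_n}\ge2^{q_n/4}$.

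Fix $m$. By compactness and uniform convergence, $\mathcal N(f_n,m)\le\mathcal N(f,m)$ for large $n$. Submultiplicativity then gives
$$2^{q_n/4}\le\mathcal N(f,m)^{\lceil q_n/m\rceil}.$$
Letting $n\to\infty$, we obtain $\mathcal N(f,m)\ge2^{m/4}$ for every $m$.
\end{proof}

\begin{lemma}\label{minimal}
$f$ is minimal.
\end{lemma}
\begin{proof}
The map $h_n^{-1}$ moves points by at most $\diam Q_n\le2/a_{n-1}$. So $H_n^{-1}$ converges uniformly to a continuous map $\pi$, with $d(\pi,H_n^{-1})\le3/a_n$. The map $\pi$ preserves Lebesgue measure and satisfies $\pi f=R\pi$. Since $R$ is minimal, $\pi$ sends every nonempty closed $f$-invariant set onto $\T^2$. Such a set contains every point that is alone in its $\pi$-fiber. It remains to show that these points are dense.

For odd $n$ let $X_n=a_n^{-1}(\Z+\frac12)$. By \eqref{drift} and the definition of $Q_n$ and $Q_{n+1}$, every point of the $n$-th or the $(n+1)$-th tower has first coordinate at distance more than $2a_n^{-3}$ from $X_n$. Let $\Xi$ be the set of $x\in\R/\Z$ with $d(x,X_n)\le a_n^{-3}$ for all large odd $n$. Since $1/a_{n+2}$ is much smaller than $a_n^{-3}$, a nested interval argument shows that $\Xi$ is dense.

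Let $z$ have first coordinate in $\Xi$, with the inequality valid for all odd $n\ge n_0$, where $n_0\ge3$ is odd. For such $n$, the closed disc $D_n$ of radius $3/a_{n+1}$ about $z$ misses the supports of $h_{n_0},\dots,h_{n+1}$. Therefore
$$\pi^{-1}(z)\subseteq H_{n+1}(D_n)=H_{n_0-1}(D_n).$$
Letting $n\to\infty$, we see that $\pi^{-1}(z)$ is a single point.

Now let $O$ be any open disc. The set $\pi(O)$ is connected and has positive area. Its projection to the first coordinate therefore contains an arc, and so meets $\Xi$. Thus $O$ contains a point that is alone in its fiber.
\end{proof}

Lemmas \ref{conv}, \ref{entropy} and \ref{minimal} prove Theorem \ref{thmB}.

\begin{proof}[Proof of Corollary \ref{cor}]
By the variational principle, a surface diffeomorphism with positive topological entropy has an ergodic measure $\mu$ with positive entropy. Ruelle's inequality \cite{Ru78}, $h_\mu(f)\le\sum_{\lambda_i>0}n_i\lambda_i$, holds for $C^1$ maps. Applied to $f$ and $f^{-1}$, it shows that $\mu$ is hyperbolic. So Theorem \ref{thmA} shows that (1) implies (2) and (3). Clearly (3) implies (4), and (4) implies (1) by Theorem \ref{thmB}.

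Finally, suppose that (1) fails. The map $f$ of Theorem \ref{thmB} has such a measure $\mu$ and no periodic point, so (2) fails for $d_0=2$. For $d_0\ge3$, take the product of $f$ with a north--south diffeomorphism of the sphere of dimension $d_0-2$. The product of $\mu$ with the Dirac mass at the hyperbolic sink is ergodic, hyperbolic and has positive entropy, while the product map has no periodic point. So (2) fails again.
\end{proof}

\end{document}
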